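\documentclass[preprint,11pt]{elsarticle}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newproof{proof}{Proof}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\renewcommand{\vec}[1]{\mathbf{#1}}
\newcommand{\orbit}{\textsc{Mahler Orbit}}

\begin{document}
\begin{frontmatter}

\title{The Reachability Sets of Three-Dimensional\\ Vector Addition Systems with States}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Hopcroft and Pansiot showed in 1979 that vector addition systems with states have semi-linear reachability sets in dimension two, but not in dimension three. We determine what the sets are in dimension three. Each is a finite union of semi-linear sets, every one cut by at most one inequality $v\le n^2$ or $v\le u_n$. Here $v$ and $n$ are affine functions of the counters, and $(u_n)$ is an orbit of a finite-state map of constant rational slope, such as the map $u\mapsto\lceil 3u/2\rceil$ from Mahler's $3/2$ problem. Up to Presburger-definable images, this is an exact characterisation. We deduce that inclusion of reachability sets, observed on two of the three counters, is Turing equivalent to the reachability problem for such orbits. With all three counters observed, it is at least as hard.
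\end{abstract}

\end{frontmatter}

\section{Introduction}

The subject of this paper is the shape of the reachability sets of vector addition systems with states (VASS), and the problem of comparing two such sets.

A VASS is a finite automaton whose transitions add integers to counters that must stay non-negative. Given two VASS with initial configurations, \emph{inclusion} asks whether every configuration reachable in the first is reachable in the second. The problem is undecidable in general~\cite{Hack76}, already for Petri nets with five unbounded places~\cite{Jan95}. The standard route to decidability is to show that a class has effectively semi-linear reachability sets. Chistikov, Haase and Halfon~\cite{CHH} take this route for commutative grammars whose counters range over the integers, and obtain the exact complexity of inclusion.

With non-negative counters, the route ends early. Hopcroft and Pansiot~\cite{HP79} proved semi-linearity for two counters, and gave a three-counter system whose reachability set is bounded by an exponential curve. To the best of our knowledge, no exact description of the reachability sets has since been given in any dimension beyond two, and decidability of inclusion in dimension three has remained open.

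\subsubsection*{Our contribution.}
The first main result, Theorem~\ref{thm:main}, is such a description for dimension three. At each state, the reachability set of a 3-VASS has the form
\begin{equation}\label{eq:form}
 S_0\ \cup\ \bigcup_{i=1}^{r}\{\vec x\in S_i : v_i(\vec x)\le G_i(n_i(\vec x))\}.
\end{equation}
The $S_i$ are semi-linear, the functions $v_i,n_i$ are affine, and each $G_i$ is either $n\mapsto n^2$ or a \emph{Mahler orbit}. The latter is an integer sequence with $u_{n+1}=\lambda u_n+\eta_n$, where $\lambda>1$ is rational and $\eta_n$ is produced by a finite automaton that reads $u_n$ modulo a fixed number. All these functions do occur. Thus three counters can produce quadratic and exponential boundaries, but no cubic or doubly exponential ones. It also follows that every fixed 3-VASS has a reachability set that is decidable in polynomial time on binary inputs.

The second main result, Theorem~\ref{thm:inclusion}, concerns inclusion. Let \orbit\ be the problem of deciding whether the automaton behind a Mahler orbit ever enters a given set of states. We show that~\eqref{eq:form} can be computed with an oracle for \orbit, and that inclusion on two observed counters is Turing equivalent to \orbit. An algorithm for inclusion in dimension three would therefore decide, for example, whether a given orbit of $u\mapsto\lceil 3u/2\rceil$ meets a given residue class. We know of no such algorithm. We do not settle decidability, and for three observed counters we prove only the lower bound.

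\subsubsection*{Related Work.}
Leroux and Sutre~\cite{LS04} showed that finitely many linear path schemes capture reachability in a 2-VASS. Fu, Yang and Zheng~\cite{FYZ24} extended this to VASS whose cycles span a plane, and we use their theorem throughout. In arbitrary dimension, Hauschildt~\cite{Hau90}, Leroux~\cite{Ler13}, and Guttenberg, Raskin and Esparza~\cite{GRE23} describe reachability sets away from the boundaries of finitely many cones. Their results leave open what happens near those boundaries, which is the question answered here.

The complexity of reachability in 3-VASS has recently been settled~\cite{CJLO25,Chen26,WT26}. These works bound the length of one run between two given configurations. The closest to ours is that of Wang and Tan~\cite{WT26}, who also pass from a monotone linear form to cuts described by a single integer. They keep a finite progression of values at each cut, whereas we need the exact largest value as a function of the linear form.

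The pumping in Section~\ref{ssec:form} is that of Kosaraju's decomposition~\cite{Kos82}. Section~\ref{ssec:exp} uses the critical graph from max-plus algebra~\cite{BCOQ92}, and the merging of cycles in Section~\ref{ssec:quad} resembles Bodart's treatment of the Heisenberg group~\cite{Bod24}. Our lower bound builds on the weak multiplication of~\cite{HP79}. The map $\lceil 3u/2\rceil$ comes from Mahler~\cite{Mah68}. Orbits of this kind also arise in rational base numeration~\cite{AFS08}, where their equidistribution is conjectured~\cite{AEV25}.

\section{Preliminaries}

This section fixes notation, collects the known results that we need, and introduces the sets that appear in the main theorem.

\subsection{General Notation.}
We write $|\vec x|$ for the maximum norm and $\vec e_j$ for the $j$-th unit vector. The letters $C$ and $\varepsilon$ denote large and small positive constants, which may change between occurrences.

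To avoid nested thresholds, we work in an ultrapower with respect to a non-principal ultrafilter on $\N$. Ordinary objects are called \emph{standard}. A number is \emph{finite} if its absolute value is below some standard number, and \emph{infinite} otherwise. We write $x=O(y)$ if $|x|\le Cy$ for some standard $C$, and $x\ll y$ if $C|x|<y$ for all standard $C$. Systems, path schemes, semi-linear sets and constants are always standard, while runs and configurations need not be.

By {\L}o\'s's theorem, first-order statements transfer in both directions. In particular, we may use induction along a non-standard run. We also use \emph{compactness}: if every element of the ultrapower of $X$ lies in the ultrapower of one of the standard sets $X_1,X_2,\dots$, then finitely many $X_i$ cover $X$. Otherwise, a sequence with $x_n\in X\setminus(X_1\cup\dots\cup X_n)$ would be a counterexample.

\subsection{Presburger Arithmetic.}
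A \emph{linear set} is a set $\vec b+\N\vec p_1+\dots+\N\vec p_r\subseteq\Z^d$, and the $\vec p_i$ are its \emph{periods}. Finite unions of linear sets are \emph{semi-linear}, and are exactly the Presburger-definable sets~\cite{GS66}. A \emph{cell} is the intersection of a rational polyhedron with a residue class. A Presburger-definable partial function is affine on each of finitely many cells, and so grows at most linearly. In two variables $(s,v)$, it is affine on residue classes within some region $\{s\ge C,\ v\ge Cs\}$.

We also need the following standard fact. A finitely generated submonoid of $\Z^d$ contains every point of the group it generates that lies in a suitable translate of the cone it generates.

\subsection{Vector Addition Systems with States.}
A \emph{3-VASS} $\V$ is a finite directed graph whose vertices are called states and whose transitions carry \emph{effects} in $\Z^3$. A \emph{configuration} consists of a state and a vector in $\N^3$. A \emph{run} is a sequence of configurations that follows transitions and adds their effects. The \emph{reachability set} consists of all configurations reachable from a given initial configuration $\vec p_0$. We number the states, so that it is a subset of $\Z^4$.

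A strongly connected component is \emph{full} if the effects of its cycles span $\Q^3$. A \emph{scheme} is an expression $\pi_0\gamma_1^*\pi_1\cdots\gamma_r^*\pi_r$ made of paths $\pi_i$ and closed walks $\gamma_i$. The end points and exponents of the runs that follow a scheme form a semi-linear set. A configuration is \emph{flatly reachable} from another one if some run between them follows a standard scheme.

\begin{proposition}\label{prop:known}
The following statements hold.
\begin{enumerate}[(a)]
\item If the cycle effects of a VASS span a space of dimension at most two, then a computable finite set of schemes captures its reachability relation \cite[Thm.~3.4]{FYZ24}.
\item For every VASS and every $K$ there is a $B$ with the following property. If each counter reaches $B$ somewhere on a run from $\vec u$, then some run from $\vec u$ of length at most $B$ ends with all counters at least $K$ (\cite{Rack78}; see \cite[Lem.~5]{CJLO25}).
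\item Petri net languages over one letter are regular~\cite{HJ94}. Hence the image in $\N$ of a reachability set under a semi-linear relation is semi-linear.
\item It is decidable whether a semi-linear set is contained in a reachability set \cite{Ler13,GRE23}.
\end{enumerate}
\end{proposition}

\subsection{Mahler Orbits and Tame Sets.}

\begin{definition}
A \emph{Mahler machine} consists of a rational \emph{slope} $\lambda>1$, a modulus $m$ with $\lambda m\in\Z$, a finite set $Q$ of states, maps $\delta\colon Q\times[0,m-1]\to Q$ and $\eta\colon Q\times[0,m-1]\to\Q$ with $\lambda r+\eta(q,r)\in\Z$, a state $q_0$, and an integer $u_0>\max|\eta|/(\lambda-1)$. It generates the sequences
\[
 u_{n+1}=\lambda u_n+\eta(q_n,u_n\bmod m),\qquad q_{n+1}=\delta(q_n,u_n\bmod m).
\]
We call $(u_n)$ a \emph{Mahler orbit}.
\end{definition}

Summing a geometric series gives $u_n=\xi\lambda^n+O(1)$, with a computable positive lower bound on $\xi$.

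\medskip
\noindent\orbit\\
\textbf{Input:} A Mahler machine and a set $B\subseteq Q$.\\
\textbf{Question:} Is $q_n\in B$ for some $n$?
\medskip

\begin{definition}
A subset of $\Z^d$ is \emph{tame} if it is a finite union of images, under semi-linear relations, of sets $\{(n,v)\in\N^2: v\le G(n)\}$, where $G$ is $n\mapsto n^2$ or a Mahler orbit.
\end{definition}

Tame sets include the semi-linear sets and are closed under semi-linear images.

\begin{lemma}\label{lem:normal}
Every tame set can effectively be written in the form~\eqref{eq:form}, where each $S_i$ with $i\ge1$ is a cell on which $v_i$ and $n_i$ take values in $\N$.
\end{lemma}
\begin{proof}
Consider one image, and let $V(\vec x,n)$ be the least $v$ such that $(n,v)$ is related to $\vec x$. Split the domain of $V$ into cells on which it is affine. The increments of $G$ tend to infinity. Hence there is an $n_0$ such that, on each cell, $G(n)-V(\vec x,n)$ increases to infinity for $n\ge n_0$.

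The values $n<n_0$ contribute a semi-linear set. So do the points $\vec x$ whose fibre in a cell is infinite, as they all belong to the image. For any other $\vec x$, it suffices to test the largest $n$ in each fibre, and this is a Presburger function of $\vec x$. \qed
\end{proof}

A \emph{frontier} is an integer-valued function $G$ on an infinite progression $s_0+L\N$ of one of two kinds:
\begin{itemize}
\item \emph{quadratic}, of \emph{rate} $1$: $G(s_0+Ln)$ is a quadratic polynomial in $n$ with positive leading coefficient;
\item \emph{exponential}, of rate $\lambda^{1/L}$: $G(s_0+Ln)=u_n+\mu n$ for a Mahler orbit of slope $\lambda$ and some $\mu\in\Z$.
\end{itemize}

\begin{lemma}\label{lem:frontier}
Let $G$ be a frontier, and let $f(s,v)=\beta v+\beta' s+\zeta(s\bmod M,v\bmod M)$ have rational coefficients with $\beta>0$ and be integer-valued on the graph of $G$. After the domain is split into residue classes and finitely many arguments are omitted, $f(s,G(s))$ is effectively a frontier of the same rate. It remains one, up to finitely many arguments, on every subprogression.
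\end{lemma}
\begin{proof}
The quadratic case is clear. By enlarging its modulus, a Mahler machine can store $u_n\bmod M$ in its state and can perform several steps at once. It remains to consider an integer sequence $w_n=\beta u_n+\zeta'(q_n)$. The state $q_n$ and the residue of $w_n$ modulo a suitable number determine $u_n\bmod m$. They therefore determine $q_{n+1}$ and $w_{n+1}-\lambda w_n$, so a tail of $(w_n)$ is a Mahler orbit. \qed
\end{proof}

A \emph{sector} is a set $\{(s,v): s\in A,\ v\equiv r \bmod m,\ Cs\le v\le G(s)\}$. Here either $A$ is an infinite progression and $G$ is a frontier or is constantly $\infty$, or $A$ is a singleton and $G(s)\in\N\cup\{\infty\}$. Sectors are tame.

\begin{lemma}\label{lem:sectors}
If $X\subseteq\N^2$ is tame, then $X\cap\{s\ge1,\ v\ge Cs\}$ is a finite union of sectors for some $C$.
\end{lemma}
\begin{proof}
Use the form~\eqref{eq:form}. On a line $s=\mathrm{const}$, each inequality has an eventually constant truth value. So we may assume that $s$ and $v/s$ are large and that $S_i$ is a residue class. The inequality holds if $n_i$ depends on $v$. Suppose that it does not. If $n_i$ is constant, or $v_i$ does not depend on $v$, then the truth value is constant. Otherwise we solve for $v$ and apply Lemma~\ref{lem:frontier}. \qed
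\end{proof}

\section{Reachability Sets of 3-VASS are Tame}\label{sec:main}

This section and the next one prove the first half of the following theorem. The converse is proved in Section~\ref{ssec:lower}.

\begin{theorem}\label{thm:main}
The reachability set of every 3-VASS is tame. Conversely, every tame set is the image of such a reachability set under a semi-linear relation.
\end{theorem}

To test whether $v\le u_n$, it suffices to compute $O(\log(v+2))$ terms of the orbit. Lemma~\ref{lem:normal} thus gives the following consequence.

\begin{corollary}
For a fixed 3-VASS and initial configuration, reachability of a target given in binary is decidable in polynomial time.
\end{corollary}

Call a possibly non-standard configuration \emph{good} if it lies in a standard tame subset of the reachability set. Whatever is flatly reachable from a good configuration is good. There are countably many tame sets, so by compactness it suffices to show that every reachable configuration is good.

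\subsection{Runs Along One Wall are Flat}

Let $K$ be the number of states of $\V$ times the largest norm of an effect. A configuration \emph{touches} a counter if that counter is at most $K$. The next lemma applies to $\V$ and, with the same $K$, to each of its components.

\begin{lemma}\label{lem:wall}
There is a computable finite set $\cL$ of schemes such that any two connected configurations are connected by a run with the following property. If the interior configurations of a factor touch no counter other than some $b$, then a scheme in $\cL$ connects the ends of that factor.
\end{lemma}
\begin{proof}
Write runs as sequences of \emph{pieces}. A piece is a positive power of a simple cycle, or a single transition that is not a self-loop. Take a run with the fewest pieces. Among the runs with the same sequence of cycles and transitions and the same length, take the one whose exponents are lexicographically largest.

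Suppose that two pieces are powers of the same cycle $\gamma$. Moving one copy of $\gamma$ from the later piece to the earlier one cannot yield a run. Hence some configuration between the two pieces, ends included, touches a counter on which $\gamma$ has negative effect. Moreover, consecutive single transitions contain no cycle. So there is a computable $M$ such that any $M$ consecutive pieces include two powers of the same cycle.

Now consider the pieces in the interior of a factor as in the statement. A cycle with non-negative effect on $b$ occurs in at most one of them. Cutting at these pieces leaves boundedly many stretches in which all powers decrease $b$. In such a stretch, $b$ is touched within any $M$ consecutive pieces, and it rises by at most $K$ during a piece. So $b$ is bounded after the first $M$ pieces. We store it in the state and apply Proposition~\ref{prop:known}(a). \qed
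\end{proof}

We prove that reachable configurations are good by induction on the multiset of the numbers of transitions of the full components, in the multiset order.

Take a run to a configuration $\vec p$. Its segments outside full components can be replaced by flat ones. So assume that it visits full components $P_1,\dots,P_r$, in this order, and put $P=P_r$. The configuration at which it enters $P$ is good, by induction applied to $\V$ without the transitions of $P$. By Lemma~\ref{lem:wall}, we may therefore assume that $\vec p$ lies in $P$ and touches a counter. We may also assume that $|\vec p|$ is infinite.

Suppose that a transition of some $P_i$ is used only finitely often. Then we replace $P_i$ by finitely many copies of $P_i$ without this transition, linked in sequence by it. Suppose instead that a counter has a finite bound while the run is in $P_i$. Then we store this counter in the states of $P_i$. In both cases we obtain a standard VASS that is smaller in our order, that contains the run, and whose runs project to runs of $\V$. So $\vec p$ is good. From now on we assume:
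\begin{quote}
$(*)$ In each $P_i$, the run uses every transition infinitely often, and every counter is infinite at some time.
\end{quote}

\subsection{Finding a Monotone Linear Form}\label{ssec:form}

A \emph{flow} from $q$ to $q'$ assigns natural numbers to transitions and satisfies the conservation equations of a path from $q$ to $q'$. It decomposes into a simple path and simple cycles.

\begin{lemma}\label{lem:balanced}
For every full component there is a constant $K_0$ with the following property. Let $\vec u,\vec u'$ be configurations in it, and let $\pi$ be a flow between their states whose effect is the difference of their counter vectors. Suppose that all entries of $\pi$ lie in $[\varepsilon N,CN]$ for an infinite $N$. Suppose also that standard paths of the component lead from $\vec u$ to a configuration with all counters at least $K_0$, and from such a configuration to $\vec u'$. Then $\vec u'$ is flatly reachable from $\vec u$.
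\end{lemma}
\begin{proof}
Let $J$ be the set of counters $j$ with $\vec u(j)\ll N$. Some non-negative combination of cycles has positive effect on all of $J$. Otherwise, linear programming duality gives a non-zero form $\phi\ge0$, supported on $J$, that is non-positive on all cycles. By fullness it is negative on some cycle, so $\pi$ decreases $\phi$ by a standard fraction of $N$. This contradicts $\phi(\vec u)\ll N$.

Hence some closed walk through all states has positive effect on $J$. The same argument applies backwards from $\vec u'$. Fix such walks in advance for all sets $J$ that admit one, and choose $K_0$ large enough to enable them from any state.

Follow the given standard path from $\vec u$, and iterate the walk $\lfloor\varepsilon'N\rfloor$ times for a small standard $\varepsilon'$. Do the same backwards from $\vec u'$. In both resulting configurations, all counters are at least a standard fraction of $N$. So are all entries of the remaining flow.

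From this flow, set aside $M$ copies of a closed walk through all states, with $M$ standard. Decompose the rest into a simple path and simple cycles, and spread the copies of each cycle evenly over the $M$ walks. The resulting path follows a standard scheme. It stays within $C'N/M$ of the line segment between the two configurations, where $C'$ does not depend on $M$. For large $M$ it is therefore a run. \qed
\end{proof}

\begin{lemma}\label{lem:form}
Under $(*)$, either $\vec p$ is flatly reachable from $\vec p_0$, or there is an integer linear form $\ell$ such that $\ell\ge0$ on the cycles of $P$, $\ell\ge-C$ where the run enters $P$, and $1\ll\ell(\vec p)\ll|\vec p|$.
\end{lemma}
\begin{proof}
Consider the segment before $P_1$ and the segments between consecutive $P_i$. The end points of each lie in a standard linear subset of the relation of a scheme. Form a standard system of linear equations over $\N$ whose unknowns are
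\begin{itemize}
\item the coefficients of the periods of these linear sets;
\item a flow for each $P_i$, between the states at which the run starts and ends there;
\item the entry vector of each $P_i$, and the exit vector of each $P_i$ with $i<r$.
\end{itemize}
The equations say that these data fit together, starting from $\vec p_0$. For a vector $\vec y$ of unknowns, let $\varphi(\vec y)\in\Z^3$ be the entry vector of $P$ plus the effect of the flow of $P$. It is not constrained. The run gives a solution $\vec y$ with $\varphi(\vec y)=\vec p$.

Let $\Gamma$ be the finitely generated monoid of homogeneous solutions, and let $\vec h$ be the sum of its generators. By $(*)$, $\vec h$ is positive on every transition of every $P_i$. For any standard $B$ there is a standard solution $\vec y_0\ge\min(\vec y,B)$ with $\vec y-\vec y_0\in\Gamma$.

The cone $D$ generated by $\varphi(\Gamma)$ contains the cycle effects of $P$, so it has dimension three. It also contains the entry vector of $P$ in any element of $\Gamma$, since the flow of $P$ can be set to zero. Thus every inner facet normal $\ell$ of $D$ has the first two required properties. Such an $\ell$ is positive on some cycle of $P$, so $\ell(\vec p)\gg1$ by $(*)$. We are done if some facet has $\ell(\vec p)\ll|\vec p|$.

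Otherwise let $n=\lfloor\varepsilon|\vec p|\rfloor$ for a small $\varepsilon$. The point $\vec p-\varphi(\vec y_0)-n\varphi(\vec h)$ lies in the group generated by $\varphi(\Gamma)$, and lies in $D$ at infinite distance from all facets. So it equals $\varphi(\vec h')$ for some $\vec h'\in\Gamma$, and a smallest such $\vec h'$ has norm $O(|\vec p|)$. The solution $\vec y_0+n\vec h+\vec h'$ ends at $\vec p$, and all its flow entries are of order $|\vec p|$.

By $(*)$ and Proposition~\ref{prop:known}(b), applied forwards and backwards, the original run has the standard paths required by Lemma~\ref{lem:balanced} at both ends of each $P_i$. If $B$ is large enough, the same paths serve for the new solution. Hence $\vec p$ is flatly reachable from $\vec p_0$. \qed
\end{proof}

\subsection{From Runs to Trajectories}\label{ssec:traj}

It remains to treat the case in which $\ell$ exists. No cycle of $P$ is negative for $\ell$. So there are integers $\psi(q)$ such that $\kappa(q,\vec x)=\ell(\vec x)+\psi(q)$ never decreases in $P$. The transitions that preserve $\kappa$ have their cycles in $\ker\ell$. By Proposition~\ref{prop:known}(a), finitely many schemes therefore capture the runs on which $\kappa$ grows by at most a given constant.

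Since $1\ll\ell(\vec p)\ll|\vec p|$, the form $\ell$ has one or two positive coefficients. If it has one, let $c$ be that counter. If it has two, let $c$ be the remaining counter. For a large standard $\kappa_0$,
\begin{equation}\label{eq:apex}
 \text{a configuration with $\kappa\ge\kappa_0$ that touches $c$ has norm $O(\kappa)$.}
\end{equation}
In the first case there is in fact no such configuration. So $\vec p$ touches a counter $a\ne c$. Let $b$ be the third counter. We distinguish two cases:
\begin{itemize}
\item the \emph{wedge case} $\ell_c\ne0$, in which $\ell_b\ell_c\le0$, and we put $\vec e=\operatorname{sign}(\ell_c)\vec e_c$ and $\vec g=|\ell_c|\vec e_b+|\ell_b|\vec e_c$;
\item the \emph{strip case} $\ell_c=0$, in which $\ell_a,\ell_b>0$, and we put $\vec e=\vec e_b$ and $\vec g=\vec e_c$.
\end{itemize}
In both cases $\ell(\vec e)>0$, $\ell(\vec g)=0$, $\vec g\ge0$ and $\vec e+\vec g\ge0$. We take $\kappa_0\ge\ell(\vec e)$.

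Let $j=b$ in the wedge case and $j=c$ in the strip case. A configuration in $P$ that touches $a$ can be written uniquely as
\[
 (q,\ \vec x+s\vec e+v\vec g),\qquad 0\le\kappa(q,\vec x)<\ell(\vec e),\quad 0\le\vec x(j)<\vec g(j),
\]
with $\vec x\in\Z^3$, $s\in\Z$ and $v\in\N$. If $s\ge1$, we call it a \emph{node} with \emph{mode} $(q,\vec x)$, \emph{level} $s$ and \emph{value} $v$. There are finitely many modes. A node is \emph{low} if $v=O(s)$. The node $\vec p$ is not low.

Take the schemes that Lemma~\ref{lem:wall} gives for $P$, together with schemes for the runs on which $\kappa$ grows by less than $\ell(\vec e)$. A \emph{step} is a pair of nodes, at levels $s<s'$, that is connected by a concatenation of at most three of these schemes. Its \emph{cost} is $s'-s$. A \emph{trajectory} is a sequence of consecutive steps.

\begin{lemma}\label{lem:low}
Let a node at level $s$ be flatly reachable from a reachable configuration $\vec u$ that is good or has norm $O(s)$. Then the node is good or low.
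\end{lemma}
\begin{proof}
Assume that $|\vec u|\le Cs$ and that the value $v$ of the node satisfies $v\gg s$. The tuple $(\vec u,s,v)$ lies in a standard linear subset $\Lambda$ of the reachability relation on which $|\vec u|\le Cs$ holds throughout. Periods with zero $s$-part have zero $\vec u$-part, and one of them has positive $v$-part. Let $m$ be a common multiple of these positive $v$-parts.

Let $A$ be the set of levels of the tuples in $\Lambda$ whose first configuration is reachable and whose value is congruent to $v$ modulo $m$. It is semi-linear by Proposition~\ref{prop:known}(c). By removing and adding periods with zero $s$-part, we reach every node of the given mode with level $s'\in A$ and value $v'\ge C's'$ congruent to $v$. This semi-linear set contains the given node. \qed
\end{proof}

The \emph{mode graph} has an edge between two modes whenever some step connects them. The next lemma is proved in Section~\ref{sec:traj}. A sector of nodes always has a fixed mode.

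\begin{lemma}\label{lem:key}
Restrict the steps to one strongly connected component of the mode graph. Let $\Sigma$ be a standard set of nodes that is a sector or is contained in some set $\{v\le Cs\}$. Let $Y$ be the set of nodes that trajectories reach from $\Sigma$. Then $Y\cap\{v\ge C's\}$ is a finite union of sectors for some $C'$.
\end{lemma}

We can now finish the induction. Replace the part of the run in $P$ by a run as in Lemma~\ref{lem:wall}. Let $\vec u$ be its last configuration with $\kappa\ge\kappa_0$ that touches $c$. If there is none, let $\vec u$ be its first configuration with $\kappa\ge\kappa_0$. In the former case $|\vec u|=O(\kappa(\vec u))$. In the latter case $\vec u$ is flatly reachable from the entry of $P$, where $\kappa\ge-C$, and is therefore good.

List the nodes on the run from $\vec u$ onwards. Before the first one, and between consecutive ones, only $b$ is touched. Group together the nodes of equal level. This gives a trajectory that ends in $\vec p$ and starts at a node flatly reachable from $\vec u$. By Lemma~\ref{lem:low}, that node is good or low.

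The trajectory splits into finitely many single steps and parts that stay in one component of the mode graph. A single step preserves the property of being good or low, by Lemma~\ref{lem:low}. A part inside a component preserves it by Lemma~\ref{lem:key}. Indeed, if its first node is low, we let $\Sigma$ consist of the reachable nodes with $v\le Cs$. Otherwise its first node is good, and Lemma~\ref{lem:sectors} places it in a sector $\Sigma$ of reachable nodes. Hence $\vec p$ is good or low. It is not low, so it is good.

\section{Trajectories Fill Sectors}\label{sec:traj}

Here we prove Lemma~\ref{lem:key}. We first reduce it to a question about the largest value at each level, and then determine this value. We may assume that the component has an edge, since otherwise $Y=\Sigma$.

For fixed modes, the steps form a semi-linear set of tuples $(s,v,s',v')$. Its periods $(\sigma,\nu,\sigma',\nu')$ satisfy $\sigma\le\sigma'$. We may \emph{shift} a step by $(\sigma,\nu)\in\N^2$, that is, add this pair to both ends, whenever $\sigma\vec e+\nu\vec g\ge0$. This is so if $\sigma\le\nu$, and also for either half of a period.

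\subsection{Values Can Be Lowered}

Fix a decomposition of the steps into linear sets. Let $m$ be a common multiple of all non-zero numbers $|\nu'-\nu|$ in its periods, and of the modulus of $\Sigma$ if that is a sector.

\begin{claim}\label{cl:down}
There is a $C$ such that, if a node of $Y$ has $v\ge Cs$, then the node of the same mode and level with value $v-m$ is in $Y$.
\end{claim}
\begin{proof}
A step of cost $k$ uses periods with $\sigma'>\sigma$ at most $k$ times. Fix a large $C_0\ge m$, and call the step \emph{idle} if $|v'-v|\le C_0k$. If $v'-v>C_0k$, the step uses some period with $\sigma'=\sigma$ and $\nu'>\nu$ at least $m$ times. Remove $i=m/(\nu'-\nu)$ copies of it and shift by $i(\sigma,\nu)$. This lowers $v'$ by $m$ and changes nothing else. In the same way, $v'$ can be raised by $m$ if $v'-v<-C_0k$.

For given modes, $s$, $s'$ and $v'-v$, the least possible $v$ is a Presburger function, and all larger $v$ are possible. So an idle step can be moved to any starting value $v\ge C_1s'$.

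Take a trajectory to the given node. First raise its steps until none has $v'-v<-C_0k$, shifting the later steps upwards each time. Then repeatedly lower the last step that is not idle, moving the idle steps after it down by $m$. If all steps are idle, move the whole trajectory down by $m$. As long as the final value is at least $Cs$, the values being moved are at least $(C-C_0)s$. For large $C$ the idle steps therefore remain steps. When the first node is moved, $\Sigma$ must be a sector, and the node stays in it. \qed
\end{proof}

Consider the graph on pairs (mode, $v\bmod m$), with edges labelled by the costs of steps. Every edge lies on a closed walk: complete it to a closed walk of modes, match the residues by shifts, and repeat this walk $m$ times. So we can treat each strongly connected component separately. Let $d$ be the greatest common divisor of the costs of its closed walks. The \emph{type} of a node is the triple (mode, $v\bmod m$, $s\bmod d$). We may assume that all nodes of $\Sigma$ have one type, and we restrict attention to the component of that type. From now on, an \emph{edge} consists of two types and a cost that some step realises.

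By shifting, each edge can be taken from every node of its source type with $s$ and $v/s$ large, with a constant change of value. This gives the following \emph{mixing property}. Let $s$ and $k$ be large. From a node with level $s$ and value $v\ge C(s+k)$, we can reach at level $s+k$ every type compatible with that level, losing at most $C'k$ in value.

Let $F(\tau,s)$ be the supremum of the values of the nodes in $Y$ with type $\tau$ and level $s$. We shall prove the following.

\begin{claim}\label{cl:frontier}
Let $s$ be infinite and $F(\tau,s)\gg s$. On some standard progression that contains $s$, there is a function $G\le F(\tau,\cdot)$ with $G(s)=F(\tau,s)$ that is a frontier or is constantly $\infty$.
\end{claim}

By Claims~\ref{cl:down} and~\ref{cl:frontier}, each node of $Y$ that has infinite level and is not low lies in a standard sector contained in $Y$. For a node of finite level, Claim~\ref{cl:down} alone gives such a sector. Lemma~\ref{lem:key} then follows by compactness.

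\subsection{Optimal Trajectories}

We turn to Claim~\ref{cl:frontier}. By transfer, $Y$ has standard nodes with $s$ and $v/s$ arbitrarily large. If $F=\infty$ at arbitrarily large levels, then by mixing $F=\infty$ at all large compatible levels, and we are done. So assume that this is not the case.

Then $v'$ is bounded among the steps with given types and given $s,v,s'$, as shifting and mixing would otherwise give $F=\infty$ at arbitrarily large levels. The largest $v'$ is a Presburger function, so every step satisfies
\begin{equation}\label{eq:bounded}
 v'\le C(v+s').
\end{equation}
For a fixed edge, let $f(s,v)$ be the largest $v'$. For large $s$ and $v/s$, it is affine on residue classes. Shifts lead from each class to every other one and do not decrease $f-v$. Hence all classes share the same linear part, and
\begin{equation}\label{eq:edge}
 f(s,v)=\lambda v+\alpha s+(\text{a function of residues of $s$ and $v$}),
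\end{equation}
where $\lambda\ge1$. Moreover, $\alpha\ge0$ if $\lambda=1$.

\begin{claim}\label{cl:dichotomy}
In the wedge case, every edge has $\alpha=0$. In the strip case, every edge has $\lambda=1$.
\end{claim}
\begin{proof}
Take $v\gg s\gg1$ and the run of a step with $v'=f(s,v)$.

In the wedge case, counter $c$ is infinite throughout this run. This is clear if $\ell_c>0$. If $\ell_c<0$, a configuration $\vec u$ in which $c$ is finite has norm $O(s)$. The rest of the run follows a scheme from $\vec u$ to a value $v'\gg s$. So the linear set that describes it has a period which increases $v'$ and changes neither $\vec u$ nor $s'$. This contradicts~\eqref{eq:bounded}. We may thus translate the run by any standard multiple of $d\vec e$, positive or negative, and so $\alpha=0$.

In the strip case, suppose that $\lambda>1$. Then $v'-v\gg s$. So the linear set that describes the run and its exponents has a period which fixes $s$ and $s'$ and increases $v'-v$. Each cycle added by this period has $\ell=0$. On the counters $a$ and $b$, the partial sums of the added effects are non-negative, and hence zero because $\ell_a,\ell_b>0$. So all added cycles have effects parallel to $\vec g$, and one of them is positive. Iterating it alone contradicts~\eqref{eq:bounded}. \qed
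\end{proof}

Fix a trajectory from $\Sigma$ that attains the value $F(\tau,s)$ in Claim~\ref{cl:frontier}. Each of its nodes is \emph{optimal}, in the sense that its value is $F$ of its type and level. Otherwise we could replace a prefix and shift the rest upwards. In particular, its nodes of finite level are standard.

Call a node \emph{regular} if it is standard, or if it lies on the graph of a standard frontier that consists of nodes in $Y$ of its own type. We must show that the last node is regular. Lemma~\ref{lem:frontier} gives two observations about our trajectory.
\begin{itemize}
\item If its first node has infinite level and is not low, then $\Sigma$ is a sector with a frontier, and this node is regular.
\item A step of finite cost from a regular node ends in a regular node.
\end{itemize}

\subsection{The Exponential Case}\label{ssec:exp}

Suppose that some edge has $\lambda>1$. By Claim~\ref{cl:dichotomy}, all edges have $\alpha=0$.

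The \emph{rate} of a cycle of edges is $(\prod\lambda)^{1/k}$, where $k$ is its cost. Slopes are bounded by~\eqref{eq:bounded}, so some simple cycle has the largest rate. Let $\rho>1$ be the larger of this rate and the rate of the frontier of $\Sigma$, if there is one. Let $\chi_\tau$ be the supremum of $\rho^{-k}\prod\lambda$ over the walks from $\tau$. It is positive and finite, and every edge of cost $k$ from $\tau$ to $\tau'$ satisfies $\lambda\chi_{\tau'}\le\rho^k\chi_\tau$. The \emph{normalised value} of a node is $z=\chi_\tau v\rho^{-s}$.

Iterate a cycle of rate $\rho$, or start from a frontier of rate $\rho$, and then use mixing. This shows that all optimal nodes from some standard level $s_1$ onwards have $z\ge\varepsilon$. We take $s_1$ large. By~\eqref{eq:bounded}, a step of cost $k$ satisfies
\[
 z'\le C\rho^{-k}z+Cs'\rho^{-s'}.
\]
So, beyond level $s_1$, steps whose cost exceeds some constant $k_1$ at least halve $z$. The other steps satisfy $z'=\theta z+O(\rho^{-s})$, where $\theta\le1$ depends on the edge. Call an edge of cost at most $k_1$ \emph{tight} if $\theta=1$.

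Consider the first node of the trajectory with level at least $s_1$. It lies in $\Sigma$, or it follows a standard node and is low by~\eqref{eq:bounded}. In either case its normalised value is finite. This value is at least $\varepsilon$, so the node is regular. From here on the error terms have a finite sum, and $z$ stays at least $\varepsilon$. So only finitely many steps are not tight, and all of them have finite cost.

Repeatedly jumping to the last visit of the current type splits a tight walk into finitely many closed walks and single steps. It therefore suffices to prove the following.

\begin{claim}
If a closed tight walk of infinite cost on our trajectory starts at a regular node, then it ends at a regular node.
\end{claim}
\begin{proof}
Let $\tau$ be the type at its ends, and let $\cT$ be the strongly connected component of $\tau$ in the graph of tight edges. Choose a multiple $L$ of the greatest common divisor of the costs of closed walks in $\cT$.

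If the starting node is standard, it is the only \emph{source}. Otherwise it lies on a frontier, which has rate $\rho$ because $\varepsilon\le z=O(1)$. After enlarging $L$, we take as sources the points of this frontier at large levels $s_n=s_0+Ln$, including the starting node. Their values are $u_n+\mu n$. Every walk in $\cT$ can be executed from every source using the maps~\eqref{eq:edge}. From level $t$ onwards, it changes the normalised value by $O(\rho^{-t})$ in total.

We claim that $\mu=0$ in the second case. A closed walk from source $n$ ends with normalised value
\[
 \xi+\chi_\tau\,(\mu n+O(1))\,\rho^{-s_n},
\]
where $\xi$ does not depend on $n$. Our walk has infinite $n$ and infinite cost, so its final level can also be reached from the sources $n-1$ and $n+1$. The former gives a larger value if $\mu>0$, and the latter does if $\mu<0$. Either would contradict optimality.

Let $U(\tau',s')$ be the largest value that walks in $\cT$ reach from the sources at type $\tau'$ and level $s'$, where it is defined. Let $t$ range over the residue class modulo $L$ of the final level of our walk. The \emph{window} at $t$ consists of the defined entries $U(\tau',s')$ with $t-k_1-L<s'\le t$. For large $t$, their positions relative to $t$ do not depend on $t$, and they include $(\tau,t)$.

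For some multiple $k_2$ of $L$, every position in the window at $t$ has a walk to every position in the window at $t+k_2$. Let $Z$ be the largest normalised entry at $t$. Then all normalised entries at $t+k_2$ equal $Z+O(\rho^{-t})$. The lower bound comes from those walks. For the upper bound, a best walk passes through the window at $t$ or starts at a later source. In normalised value, a later source is within $O(\rho^{-t})$ of a source in that window, since $\mu=0$.

Each entry of the window at $t$ thus differs by a bounded offset from a fixed multiple of $U(\tau,t)$, and $U(\tau,t+L)=\rho^LU(\tau,t)+O(1)$. All these factors are rational, because they are quotients of the slope products of two tight walks from a common position. So the offsets take finitely many values.

In the case of a frontier, the differences $D_n=U(\tau,s_n)-u_n\ge0$ satisfy $D_{n+1}=\rho^LD_n+O(1)$. If they tend to infinity, the sources eventually play no part in the maxima that define $U$. Otherwise they are bounded.

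Now take as a state the offsets of the window. If $D_n$ is bounded, add the latest $D_n$ and the state of the machine for $(u_n)$. By~\eqref{eq:edge}, this state and $U(\tau,t)$ modulo a fixed number determine both the next state and $U(\tau,t+L)-\rho^LU(\tau,t)$. So a tail of $U(\tau,\cdot)$ is a Mahler orbit. By optimality, it passes through the end of our walk. \qed
\end{proof}

\subsection{The Quadratic Case}\label{ssec:quad}

Suppose finally that all edges have $\lambda=1$. Decompose the steps between given types into linear sets. No period has $\sigma=\sigma'=0$ and $\nu'>\nu$, as it would contradict~\eqref{eq:bounded} or give an edge of larger slope. So all steps satisfy
\begin{equation}\label{eq:additive}
 v'\le v+Cs'.
\end{equation}
If all edges have $\alpha=0$, then likewise no period has $\sigma=\sigma'$ and $\nu'>\nu$, and so $v'\le v+C(s'-s)$.

Assume first that all edges have $\alpha=0$, or that $\Sigma$ has an exponential frontier. The last node is not low, so in both cases $\Sigma$ is a sector with a frontier $G$. If the trajectory starts at level $s_0$, its final value is at most $G(s_0)+C(s-s_0)$ in the first case, and at most $G(s_0)+Cs^2$ in the second. Mixing gives $F(\tau,s)\ge G(s-k)-C$ for some finite $k$. Hence $s-s_0$ is finite, and the last node is regular.

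We may therefore assume that some edge has $\alpha>0$ and that $\Sigma$ has no exponential frontier. Iterating a closed walk through this edge shows that optimal nodes from some standard level $s_1$ onwards have $v\ge\varepsilon s^2$. As before, the first node of the trajectory with level at least $s_1$ is regular, for any large standard $s_1$. It is standard or lies on a quadratic frontier. We discard what precedes it.

\emph{Costs are bounded.} Suppose that a step from $(s,v)$ has infinite cost. Then $s$ is infinite by~\eqref{eq:additive}, and the step uses a period with $\sigma'>\sigma$ infinitely often. Remove a standard number $i$ of copies of it and shift by $i(\sigma',\nu')$. The resulting step has the same end, and starts at $(s+i(\sigma'-\sigma),\ v+O(1))$. For a suitable $i$, a closed walk through the edge with $\alpha>0$ leads from $(s,v)$ to this level and gains an infinite amount. This contradicts optimality. So all costs are finite, and hence so is their maximum.

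\emph{Cycles can be merged.} Only finitely many edges are now in use. Record $s$ modulo a larger number in the types, so that each of these edges acts exactly as
\[
 (s,v)\mapsto(s+k,\ v+\alpha s+\beta).
\]
The residue of $v$ plays no part, since $f-v$ is monotone in $v$. Each elementary change below alters the values near level $s$ by $O(s)$. Optimal nodes have $v\ge\varepsilon s^2$, so for large $s_1$ such a change turns an optimal trajectory into a valid one.

Let $\gamma$ be a simple cycle, and suppose that the word of edges is $A\gamma B\gamma A'$. Changing it to $A\gamma\gamma BA'$ or to $AB\gamma\gamma A'$ alters the final value by opposite amounts. By optimality, both amounts are zero. So we can merge any two powers of the same cycle, one copy at a time. Take an optimal word with the fewest pieces, in the sense of Lemma~\ref{lem:wall}. Each simple cycle occurs in at most one piece, so there are finitely many pieces.

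\emph{One long power suffices.} A power of $\gamma$ that leads from level $x$ to level $y$ gains $a_\gamma(y^2-x^2)+b_\gamma(y-x)$, for constants $a_\gamma$ and $b_\gamma$. A start on a quadratic frontier at an infinite level behaves in the same way, and we count it as an initial power with infinite exponent.

Take two successive powers with infinite exponents and coefficients $a$ and $a'$. The part between them has finite cost. The infinite level $x$ at which the first power ends can be moved in either direction by a suitable standard amount. As a function of $x$, the final value is $(a-a')x^2+bx+\mathrm{const}$, with $b$ standard. Optimality forces $a=a'$ and then $b=0$. So we can move $x$ until the second exponent is finite, and the trajectory remains optimal.

In the end, exactly one exponent is infinite. Letting it range over all large integers gives a polynomial family of end nodes. This family is quadratic, since $v\ge\varepsilon s^2$, and so its members are reached by valid trajectories. The last node is therefore regular.

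This completes the proofs of Claim~\ref{cl:frontier}, of Lemma~\ref{lem:key}, and of the first half of Theorem~\ref{thm:main}.

\section{Inclusion for 3-VASS}

We now apply Theorem~\ref{thm:main} to the comparison of reachability sets. Besides inclusion of the entire sets, we consider the variant in which one counter is not observed.

\medskip
\noindent\textsc{Two-Counter Inclusion}\\
\textbf{Input:} Two 3-VASS, each with an initial configuration and a target state.\\
\textbf{Question:} Is every pair of values of the first two counters that the first VASS reaches at its target also reached by the second VASS at its target?
\medskip

\begin{theorem}\label{thm:inclusion}
\begin{enumerate}[(i)]
\item The description~\eqref{eq:form} of the reachability set of a 3-VASS is computable with an oracle for \orbit.
\item \textsc{Two-Counter Inclusion} is Turing equivalent to \orbit.
\item The complement of \orbit\ reduces to inclusion, and to equality, of the entire reachability sets of 3-VASS.
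\end{enumerate}
\end{theorem}

\subsection{The Lower Bound}\label{ssec:lower}

\begin{lemma}\label{lem:realise}
From a Mahler machine and a set $B$ of its states, one can construct a 3-VASS $\V_B$ whose reachability set at a sink state consists of the triples $(x,n,y)$ with $x+y\le u_n$ if $q_n\notin B$, and with $x+y\le u_n+1$ if $q_n\in B$. At all other states, the reachability set does not depend on $B$.
\end{lemma}
\begin{proof}
Write $\lambda=a/b$, and let $M$ be a positive multiple of $m$ with $(\lambda-1)^2M\ge2\max|\eta|$. The \emph{main states} are the pairs $(q,r)$ with $0\le r<M$, and each has a loop with effect $(1,0,-1)$. We start in $(q_0,u_0\bmod M)$ with counters $(u_0,0,0)$. For each main state $(q,r)$ and each $0\le j<b$, there is a \emph{round} consisting of
\begin{itemize}
\item a transition with effect $(-r-jM,\,1,\,0)$ to a fresh state;
\item a loop at that state with effect $(-bM,\,0,\,aM)$;
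\item a transition with effect $(0,0,w)$ to the main state $(\delta(q,r\bmod m),\ w\bmod M)$, where $w=\lambda(r+jM)+\eta(q,r\bmod m)$.
\end{itemize}

Let $T=x+y$ at the start of a round, and let $t\ge0$ be $T$ minus the amount that the round takes from $x$. After the round, $x+y=\lambda T+\eta(q,r\bmod m)-(\lambda-1)t$. It is possible to have $t=0$ in each of the first $n$ rounds. The run is then in the state $(q_n,u_n\bmod M)$ with $x+y=u_n$.

In the first round with $t>0$, the number $t$ is a multiple of $M$. So $x+y$ falls behind the orbit by at least $(\lambda-1)M$. Each later round turns a deficit $\Delta$ into one of at least $\lambda\Delta-2\max|\eta|\ge\Delta$. Such a run therefore has $x+y<u_n$ from then on.

Finally, add a sink with loops $(1,0,-1)$, $(-1,0,1)$ and $(-1,0,0)$. Connect each main state $(q,r)$ to it, with effect $(1,0,0)$ if $q\in B$ and with effect zero otherwise. \qed
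\end{proof}

The reachability set of $\V_\emptyset$ is contained in that of $\V_B$. The reverse inclusion holds exactly if the orbit avoids $B$, and this is already visible on the first two counters at the sink. This proves part~(iii) of Theorem~\ref{thm:inclusion} and one direction of part~(ii).

For an illustration, recall Mahler's question~\cite{Mah68}: is there a $\xi>0$ such that all fractional parts of $\xi(3/2)^n$ lie below $1/2$? The integer parts would form an orbit of $\lceil3u/2\rceil$ that avoids the class $3$ modulo $4$. Lemma~\ref{lem:realise} gives two fixed 3-VASS whose reachability sets coincide precisely for those starting values $u_0\ge2$ whose orbit avoids this class. Showing that the two sets always differ would answer Mahler's question.

We can also complete Theorem~\ref{thm:main}. Lemma~\ref{lem:realise} yields the set $\{v\le u_n\}$. For the square, take states $q,q'$ with loops $(-1,1,1)$ and $(1,-1,1)$, respectively. Add a transition of effect zero from $q$ to $q'$, one of effect $(1,0,1)$ back, and a loop $(0,0,-1)$ at $q$. Starting in $q$ with empty counters, $(n,0,v)$ is reachable at $q$ exactly if $v\le\sum_{i<n}(2i+1)=n^2$. Finite unions are obtained by an initial non-deterministic choice.

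\subsection{The Upper Bound}

\begin{lemma}\label{lem:planar}
Inclusion between tame subsets of $\Z^2$ is decidable with an oracle for \orbit.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:normal}, we must decide whether a cell $S$ contains a point that satisfies at most one inequality $v_0\le G_0(n_0)$ and inequalities $v_i>G_i(n_i)$ for $1\le i\le k$. We may assume that no $n_i$ is constant. The problem is decidable on any line, because there each inequality has an effectively eventually constant truth value in both directions. It is also decidable if $k=0$, by Lemma~\ref{lem:normal} in dimension zero.

Let $k\ge1$, and choose integer coordinates $(s,v)$ in which $n_1$ is an increasing function of $s$ alone. In a solution, $s$ is bounded below and $s=O(\sqrt{|v|}+1)$. After checking finitely many lines and treating the two signs of $v$ separately, we may assume that $s$ and $v/s$ are large and that $S$ is a residue class.

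There is no such solution if, for some $i\ge1$, $n_i$ depends on $v$ or $v_i$ does not. Suppose that this is not the case. There is a solution if the inequality with index $0$ is absent, or $n_0$ depends on $v$, or $v_0$ does not. In the remaining case, let $G_i'(s)$ be the largest $v$ in the residue class with $v_i\le G_i(n_i)$. By Lemma~\ref{lem:frontier}, we may assume that the $G_i'$ are frontiers on a common progression. We must decide whether $G_0'>G_i'$ holds for all $i\ge1$ at some argument.

The sign of $G_0'-G_i'$ is effectively eventually constant, unless both frontiers are exponential with the same slope $\lambda$. In that case the difference $D_n$ of their orbits satisfies $D_{n+1}=\lambda D_n+O(1)$. If $D_n$ leaves a computable interval, then it diverges geometrically. Until then, the machine of $G_0'$ can keep $D_n$ and the state of the other machine in its own state. So the oracle tells us whether $D_n$ ever leaves the interval.

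If it does, we find by simulation a point from which the sign is constant. If it does not, then $G_0'-G_i'=D_n+\mu n$ has an effectively eventually constant sign when $\mu\ne0$. When $\mu=0$, its sign is determined by the state of the enlarged machine. We enlarge the machine in this way for all such $i$ and check the finitely many early arguments directly. One more query then decides the rest. \qed
\end{proof}

It remains to prove part~(i) of Theorem~\ref{thm:inclusion}. Part~(ii) then follows from Lemma~\ref{lem:planar}, since projections of tame sets are tame.

Let $W$ be the set of reachable configurations that touch a counter. It is tame by Theorem~\ref{thm:main}, and it lies in finitely many planes. By Lemma~\ref{lem:wall}, the reachability set is the image of $W\cup\{\vec p_0\}$ under $\cL$, where we include the empty scheme in $\cL$. So it suffices to find $W$.

We enumerate the tame sets $W'$ of configurations that touch a counter. Lemma~\ref{lem:planar} lets us test whether $W'$ contains all such configurations in the image of $W'\cup\{\vec p_0\}$ under $\cL$. If it does, then $W\subseteq W'$, and $W$ itself passes this test. For the opposite inclusion, we enumerate in parallel the sets that are \emph{certified} by the following rules.
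\begin{enumerate}[(1)]
\item Every semi-linear subset of the reachability set is certified.
\item Finite unions of certified sets, and their images under schemes, are certified.
\item Let $\iota$ map finitely many copies of $\N^2$ affinely into $\Z^4$. Let $R$ be a semi-linear relation on these copies that strictly increases the first coordinate and that $\iota$ maps into the relation of finitely many schemes. If $Z$ is certified, $X$ is tame and $X\subseteq\iota^{-1}(Z)\cup R(X)$, then $\iota(X)$ is certified.
\end{enumerate}
Certified sets contain only reachable configurations; for rule~(3), use induction on the first coordinate. The premises can be checked by Proposition~\ref{prop:known}(d) and Lemma~\ref{lem:planar}. With $R=\emptyset$, rule~(3) allows us to pass to tame subsets that lie in planes.

The proof in Section~\ref{sec:main} remains valid if ``good'' means lying in a standard certified set. Certificates for the smaller VASS in the induction project to certificates for $\V$. Flat images are covered by rule~(2), and the sets from Lemma~\ref{lem:low} by rule~(1).

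For Lemma~\ref{lem:key}, we apply rule~(3) with $X=Y\cap\{v\ge C's\}$ and with the steps as $R$. Let $Z$ consist of $\Sigma$ if it is a sector, the semi-linear sectors of $X$, and the nodes with $v\le C''s$ in the other sectors of $X$. The last set is semi-linear, because frontiers grow faster than linearly. Sectors with a frontier arise only where~\eqref{eq:bounded} holds. So, for large $C''$, each node of $X$ outside $Z$ has a predecessor in $X$, as rule~(3) requires.

By compactness, the reachability set is certified, and hence so is $W$. The search therefore terminates with a description of $W$. This completes the proof of Theorem~\ref{thm:inclusion}.

\section{Conclusion}

We have extended the theorem of Hopcroft and Pansiot to the first dimension in which semi-linearity fails. Up to semi-linear images and finite unions, a third counter adds exactly the sets $\{v\le n^2\}$ and $\{v\le u_n\}$ for Mahler orbits $(u_n)$. The same orbits govern inclusion: on two observed counters, it is decidable if and only if \orbit\ is.

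It remains open whether an oracle for \orbit\ also suffices when all three counters are observed. By Theorem~\ref{thm:inclusion}(i), this is now a question about the sets~\eqref{eq:form}. Further number theory appears to be needed. For example, deciding whether $\{y+z\le u_x\}$ is contained in $\{y\le w_x\}\cup\{z\le(x+y)^2\}$ requires comparing one Mahler orbit with the square of another.

\end{document}
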